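\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{{\rm d}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\smallskip\noindent$\blacklozenge$ \emph{#1}}

\title{Non-collision singularities of point vortices and the inviscid limit}
\author{Claude}
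\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Point vortices in the plane can collide in finite time, as Gr\"obli's triangles show. We determine when their motion can end in another way, which is the analogue for vortices of Painlev\'e's problem in celestial mechanics. For at most four vortices every singularity is a collision, whereas non-collision singularities exist for five or more. In contrast with the gravitational case, they can take place in a bounded region. We also construct eight vortices, four of which reach infinity in finite time at any prescribed rate. The mechanism is a small dipole that bounces among the other vortices along an itinerary of our choice. As an application, we show that past such a singularity the Navier--Stokes solutions issued from converging point vortex data can have vanishing viscosity limits that violate the Helmholtz--Kirchhoff law, and so are not weak solutions of the Euler equations.
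\end{abstract}

\maketitle

\section{Introduction}

Since Helmholtz and Kirchhoff, concentrated planar vortices have been modelled by a Hamiltonian system of particles with logarithmic interaction. Its solutions need not be global: Gr\"obli \cite{Gr} found in 1877 that three vortices can spiral into a common point in finite time. For the gravitational $N$-body problem, Painlev\'e \cite{Pa} asked whether collisions are the only way in which a solution can cease to exist. He proved that this is so for three bodies, and von Zeipel \cite{vZ} showed that any other singularity must be unbounded. Examples came much later. After the work of Mather and McGehee \cite{MM} on a regularized problem, they were obtained by Xia \cite{Xia} for five bodies and by Xue \cite{Xue} for four.

For vortices, the corresponding theory covers circulations with no vanishing partial sum. In that case solutions are bounded on bounded time intervals and almost every solution is global \cite[Chapter~4]{MP}. The trajectories are also H\"older continuous up to the singular time \cite{DGC}, so every singularity is a collision. See \cite{GC} for results under a weaker assumption. These hypotheses exclude the dipole, a pair of opposite vortices whose speed is inversely proportional to its size. To our knowledge, it was not known whether in the presence of dipoles a vortex can fail to have a limit at the singular time, or can escape to infinity.

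The question matters for viscous flows, because the first singularity is where the description of the inviscid limit stops. Before that time, Gallay \cite{Ga} proved that the Navier--Stokes solution issued from point vortices follows the point vortex motion. Dolce and Gallay \cite{DG} ask whether this limit can provide a continuation after a collapse. The approach to a Gr\"obli collision was recently described by Dolce and Tirotta \cite{DT} and by Nguyen \cite{Ng1,Ng2}. Dolce and Tirotta also realized the vortex bursts of Grotto and Pappalettera \cite{GP} as vanishing viscosity limits, from initial positions that depend on the viscosity. Bursts are nonunique, but they do solve the Euler equations in the weak sense. So do the nonunique solutions with vorticity in $L^p$ constructed in \cite{Ch,Co,HQSZ}.

The purpose of this paper is to answer Painlev\'e's question for every number of vortices, and to show that after the new singularities the inviscid limit may leave the class of Euler solutions.

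\subsection{Mathematical setting}
We identify $\R^2$ with $\C$ and consider the vorticity equation
\begin{equation}\label{eq:NS}
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=\nabla^\perp\Delta^{-1}\omega,\qquad
\omega|_{t=0}=2\pi\sum_{j=1}^N\kappa_j\delta_{z_j^{\rm in}},
\end{equation}
with distinct points $z_j^{\rm in}$ and $\kappa_j\in\R\setminus\{0\}$. We refer to the $\kappa_j$ as the circulations. This problem has a unique global solution that is bounded in $L^1$ \cite{GG}. The Helmholtz--Kirchhoff system is
\begin{equation}\label{eq:HK}
\dot z_j=i\sum_{k\ne j}\frac{\kappa_k}{\bar z_j-\bar z_k},\qquad j=1,\dots,N.
\end{equation}
It conserves the impulses $\sum\kappa_jz_j$ and $\sum\kappa_j|z_j|^2$ and the energy
\[
H=-\sum_{j<k}\kappa_j\kappa_k\log|z_j-z_k|.
\]
It is also reversible: if $z(t)$ is a solution, then so is $\bar z(-t)$. We use Gallay's theorem \cite{Ga} in the following form. If the solution of \eqref{eq:HK} with datum $z^{\rm in}$ exists on $[0,T]$, there is a constant $C$, depending on this solution but not on $\nu$, such that
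\begin{equation}\label{eq:Gallay}
\Big\|\omega(t)-\sum_{j=1}^N\frac{\kappa_j}{2\nu t}\,e^{-|\,\cdot\,-z_j(t)|^2/(4\nu t)}\Big\|_{L^1}\le C\nu t,\qquad 0<t<T.
\end{equation}

\begin{definition}
A solution of \eqref{eq:HK} has a \emph{singularity} at $T<\infty$ if its maximal interval of existence ends at $T$. The singularity is a \emph{collision} if every $z_j(t)$ has a limit in $\C$ as $t\to T$. Otherwise it is a \emph{non-collision singularity}.
\end{definition}

All our examples have $N=n+4$ vortices, with positions and circulations
\begin{equation}\label{eq:circ}
(z_+,z_-,z_1,\dots,z_n,p_+,p_-),\qquad (A,A,\kappa_1,\dots,\kappa_n,1,-1).
\end{equation}
Here $A$ is a large numerical constant, fixed in Section~\ref{sec:eff}. We call $(z_+,z_-)$ the \emph{binary} and $(p_+,p_-)$ the \emph{dipole}.

\subsection{Main results}
Our first theorem identifies the number of vortices for which non-collision singularities appear.

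\begin{theorem}\label{thm:painleve}
\begin{enumerate}[label=\roman*),leftmargin=*]
\item If $N\le4$, every singularity of \eqref{eq:HK} is a collision, whatever the circulations.
\item Let $N=n+4\ge5$ and let $\kappa_1,\dots,\kappa_n$ be any nonzero numbers. With the circulations \eqref{eq:circ}, there is a bounded solution of \eqref{eq:HK} on a finite interval $[0,T)$ such that $p_+$ and $p_-$ have no limit as $t\to T$.
\end{enumerate}
\end{theorem}

Thus von Zeipel's theorem is false for vortices. Unbounded singularities exist as well.

\begin{theorem}\label{thm:escape}
Let $n=4$ and $\kappa_1=-\kappa_2=\kappa_3=-\kappa_4=1/\sqrt2$. Let $X\in C^1([0,1))$ be any nondecreasing real function with $X(t)\to+\infty$ as $t\to1$. There are $t_0<1$ and a solution of \eqref{eq:HK} on $[t_0,1)$, with the eight circulations \eqref{eq:circ}, such that
\[
z_\pm(t)\to0,\qquad z_j(t)-X(t)\to0\quad(j=1,\dots,4),\qquad\text{as }t\to1.
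\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm:escape} and \eqref{eq:Gallay} give a fixed sum of eight Dirac masses for which the Navier--Stokes solutions are not tight on a bounded time interval. With $T=1-t_0$, they satisfy
\[
\liminf_{\nu\to0}\ \sup_{0<t<T}\int_{|y|>L}|\omega(y,t)|\,\dd y\ge4\sqrt2\,\pi\qquad\text{for every }L>0.
\]
\end{remark}

\begin{remark}
We do not know whether escape to infinity is possible with five, six or seven vortices. Nor do we know whether the singular initial data form a null set for all circulations. Each of our examples is selected by infinitely many shooting conditions.
\end{remark}

\subsection{The vanishing viscosity limit after a singularity}
In the examples of Theorem~\ref{thm:painleve}, the binary merges into one vortex of circulation $\kappa_0:=2A$, and the dipole shrinks to zero size. What remains is a configuration $x=(x_0,\dots,x_n)$ of $n+1$ distinct vortices. One would expect it to continue according to \eqref{eq:HK}. The relevant system is instead
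\begin{equation}\label{eq:control}
\kappa_j\dot x_j=i\sum_{k\ne j}\frac{\kappa_j\kappa_k+\theta_{jk}(t)}{\bar x_j-\bar x_k},\qquad j=0,\dots,n.
\end{equation}
Here $\theta$ is a \emph{control}, meaning a family of measurable functions with
\[
\theta_{jk}=\theta_{kj}\ge0,\qquad\theta_{0k}=0,\qquad\sum_{1\le j<k\le n}\theta_{jk}=1.
\]
Following Schochet \cite{Sc}, we call a bounded family of measures a weak solution of the Euler equations if, for all $\varphi\in C_c^\infty(\R^2)$,
\begin{equation}\label{eq:weak}
\frac{\dd}{\dd t}\int\varphi\,\dd\omega=\iint_{y\ne y'}\frac{(\nabla\varphi(y)-\nabla\varphi(y'))\cdot(y-y')^\perp}{4\pi|y-y'|^2}\,\dd\omega(y)\,\dd\omega(y').
\end{equation}

\begin{theorem}\label{thm:viscous}
Let $n\ge2$. The solution $z$ in Theorem~\ref{thm:painleve}\,ii) can be chosen so that $z_\pm\to x_0^T$ and $z_j\to x_j^T$ as $t\to T$, with distinct limits, and so that the following holds for some $T'>T$.

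Let $\theta$ be any control, and let $x^\theta$ solve \eqref{eq:control} on $[T,T']$ with $x^\theta(T)=x^T$. There are viscosities $\nu_m\to0$ and initial positions $z^{{\rm in},m}\to z(0)$ such that the solutions $\omega^m$ of \eqref{eq:NS} converge weakly-$*$ to the point vortex solution $z$ for $t<T$, and
\begin{equation}\label{eq:limit}
\omega^m(t)\overset{*}{\rightharpoonup}2\pi\sum_{j=0}^n\kappa_j\delta_{x^\theta_j(t)}\qquad\text{for }T<t\le T'.
\end{equation}
The limit does not satisfy \eqref{eq:weak} on any subinterval of $(T,T')$. If $n=3$, different controls give different limits.
\end{theorem}

\begin{remark}
As in \cite{DT}, the initial positions depend on the viscosity. Here they converge to distinct points, so no vorticity is hidden in the limit at time zero. We do not prove the result for positions independent of $\nu$. The discrepancy between \eqref{eq:control} and \eqref{eq:HK} comes from a diagonal defect measure in the sense of Poupaud \cite{Po}, carried by the segments that join the vortices. The theorem concerns point vortices, whose energy is infinite, and it says nothing about vortex sheets.
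\end{remark}

\subsection{Main ideas}
A dipole of size $d$ moves with speed $1/d$ and carries an impulse of size $d$. When it meets a vortex, it can be deflected through any angle, depending on the impact parameter. A change of order $d$ in its direction changes the next impact parameter by order one. A one-parameter family of orbits can therefore be steered along any itinerary.

Each bounce displaces the target by an amount of order $d$, and there are about $1/d$ bounces per unit time. The average effect is of order one, even as $d\to0$. This is the origin of \eqref{eq:control}, in which $\theta_{jk}$ is the fraction of time spent between $x_j$ and $x_k$.

\step{First difficulty.} A singularity requires $d\to0$, and conservation of energy ties $d$ to the positions of the other vortices. We use the binary as an energy reservoir. By always hitting the member that is moving away, the dipole shrinks and the binary tightens, and both sizes vanish in finite time. This rule depends on the rapidly rotating phase of the binary, so the itinerary cannot be fixed in advance. We propagate a cone condition, which ensures that all orbits of the current family have almost the same phase and can share the next decision.

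\step{Second difficulty.} The dipole must also drive other vortices to infinity. We use a square of four alternating vortices, which is an equilibrium of \eqref{eq:control} when the dipole visits its six edges equally often. By changing these frequencies slightly, a square of side $\alpha$ can be translated at speed of order $1/\alpha$ and shrunk at the same time. To pass from this controlled motion to a true solution, we work backward from the singular time. The binary then lets us make the errors as small as needed on each time interval, and no stability estimate is required.

\smallskip
Several ingredients come from elsewhere. A messenger that travels between subsystems and extracts energy from a binary is the classical device of \cite{MM,Xia,Xue}, and arbitrarily fast escape is known for gravitating bodies \cite{SX}. The energy exchange with a moving target is that of the Fermi--Ulam model. The scattering of a dipole by one vortex is an integrable problem studied in \cite{Gr,Ar,AGO}. The use of expanding curves is standard in hyperbolic dynamics \cite{Mo}, and chains of near-collisions are shadowed in \cite{BM}. Fast dipoles produce an average stress along lines in the convex integration scheme of \cite{BCK}. Vortices are controlled by an additional vortex with prescribed trajectory in \cite{DoG}. In our construction every vortex, including the dipole, solves \eqref{eq:HK}.

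\subsection{Notations and conventions}
The vortices other than the dipole are called \emph{scatterers}, and $Z=(z_l)_l$ denotes their positions. We write $V(Z)$ for the right-hand side of \eqref{eq:HK} for the scatterers alone, and $\mathbf e_j$ for the $j$-th coordinate vector. We set
\begin{equation}\label{def:W}
W^{jk}(Z)=\frac{i}{\bar z_j-\bar z_k}\Big(\frac{\mathbf e_j}{\kappa_j}-\frac{\mathbf e_k}{\kappa_k}\Big)=W^{kj}(Z).
\end{equation}
With the same notation for the configuration $x$, system \eqref{eq:control} reads $\dot x=V(x)+\sum_{j<k}\theta_{jk}W^{jk}(x)$. Constants $C$ may depend on the circulations.

\section{Helmholtz--Kirchhoff dynamics of a dipole}\label{sec:scat}

\subsection{The equations}
Set
\[
c=\tfrac12(p_++p_-),\qquad D=p_+-p_-,\qquad d=|D|,\qquad v=-iD/d.
\]
System \eqref{eq:HK} is equivalent to
\begin{equation}\label{eq:dip}
\dot c=\frac vd+\frac{u(p_+)+u(p_-)}2,\qquad\dot D=-i\sum_l\kappa_lq_l,\qquad\dot z_l=V_l(Z)+iq_l,
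\end{equation}
where
\[
u(y)=i\sum_l\frac{\kappa_l}{\bar y-\bar z_l},\qquad q_l=\frac{\bar D}{(\bar p_+-\bar z_l)(\bar p_--\bar z_l)}.
\]
The energy is
\begin{equation}\label{eq:energy}
H=\log d-\sum_{l<l'}\kappa_l\kappa_{l'}\log|z_l-z_{l'}|-\sum_l\kappa_l\log\frac{|p_+-z_l|}{|p_--z_l|}.
\end{equation}
The position of the dipole relative to $z_j$ is described by
\[
\zeta_j=\frac{c-z_j}{D}=\xi+i\eta,\qquad\xi=\frac{\Im((c-z_j)\bar v)}d,\qquad\eta=-\frac{\Re((c-z_j)\bar v)}d.
\]
So $\xi$ is the impact parameter and $\eta$ is the distance left to travel, both in units of $d$.

\subsection{Scattering by one vortex}
Suppose that there is a single scatterer, of circulation $\kappa$. In the time $\tau$ defined by $\dd t=d^2\,\dd\tau$, system \eqref{eq:dip} gives
\begin{equation}\label{eq:three}
\partial_\tau\zeta=-i+i(2\kappa\xi-1)Q,\qquad\partial_\tau\log D=-i\kappa Q,\qquad Q=\frac1{\bar\zeta^2-1/4}.
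\end{equation}

\begin{lemma}\label{lem:scat}
For every $\kappa\ne0$ there are a compact interval $I$ and constants $R_0,C$ with the following properties. If $R\ge R_0$ and $b\in I$, the solution of \eqref{eq:three} starting at $\zeta=b+iR$ reaches $\zeta=b-iR$ within time $CR$. Along the way,
\begin{equation}\label{eq:scatbounds}
|\xi|\le C,\qquad|\eta|\le R,\qquad|\zeta\pm\tfrac12|\ge C^{-1},\qquad\int\frac{\dd\tau}{(1+|\eta|)^2}\le C,
\end{equation}
and $\log d$ varies by at most $C$. The total change of $\log D$ is $i\Theta_R(b)$, where $\Theta_R$ is real, $C^{-1}\le|\Theta_R'|\le C$ on $I$, and $\Theta_R(I)$ has length at least $4\pi$.
\end{lemma}

\begin{proof}
The change $(\kappa,\zeta,D)\mapsto(-\kappa,-\bar\zeta,\bar D)$ preserves \eqref{eq:three}, so we may assume $\kappa>0$. We have
\begin{equation}\label{eq:xi}
\partial_\tau\xi=\frac{2(1-2\kappa\xi)\,\xi\eta}{|\zeta^2-1/4|^2},\qquad
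\partial_\tau\eta\big|_{\eta=0}=-\frac{\xi^2-2\kappa\xi+3/4}{\xi^2-1/4}.
\end{equation}
By \eqref{eq:three}, $(1-2\kappa\xi)d^2$ is constant. Together with \eqref{eq:energy}, this gives the first integral
\[
\cG(\zeta)=(1-2\kappa\xi)\Big|\frac{\zeta+1/2}{\zeta-1/2}\Big|^{2\kappa}.
\]

\step{The orbits.} Consider an orbit in the quadrant $\{\xi<0,\ \eta>0\}$. There $\xi$ decreases. Since $\cG$ is a positive constant, $\xi$ stays bounded and $\zeta$ stays away from $-1/2$. Moreover $\partial_\tau\eta<0$ when $\eta$ is large, so the orbit is bounded.

If it remained in the quadrant forever, its limit set would lie on a line $\xi=\mathrm{const}<0$. By \eqref{eq:xi}, this set would be an equilibrium on the negative real axis, and the second formula in \eqref{eq:xi} shows that there is none. So the orbit reaches the real axis, and the same formula shows that it does so transversally. By the symmetry $(\tau,\eta,\arg D)\mapsto(-\tau,-\eta,-\arg D)$, it then continues as its own mirror image. The two halves contribute equally to $\arg D$ and oppositely to $\log d$.

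For $|\xi|\le2$ and $|\eta|\ge\eta_0$, with $\eta_0$ large, we have $|\partial_\tau\eta+1|\le1/2$. In this region $\dd\xi/\dd\eta$ and $\dd\log D/\dd\eta$ are $O(\eta^{-2})$, and so are their derivatives in $\xi$. Hence the transition map from $\eta=R$ to $\eta=\eta_0$ converges in $C^1([-1,1])$ as $R\to\infty$. The limit defines, for each $b\in[-1,1]$, an orbit with $\xi\to b$ as $\eta\to+\infty$. On this orbit $\cG=1-2\kappa b$. For $b<0$, let $\Theta(b)$ be the total change of $\arg D$ along it.

On any compact $I\subset(-1,0)$, we conclude that $\Theta_R\to\Theta$ in $C^1$ and that \eqref{eq:scatbounds} holds. The bound on $\log d$ follows from \eqref{eq:three} and \eqref{eq:scatbounds}. It remains to show that $\Theta'(b)\ge C^{-1}/|b|$ for small $b<0$, since $I$ can then be chosen near $0$.

\step{The deflection.} The line $\xi=0$ is invariant. On it, $\partial_\tau\eta=-1+(\eta^2+1/4)^{-1}$, so the orbit with $b=0$ converges to the equilateral configuration $\zeta_*=i\sqrt3/2$. Since $\log\cG$ vanishes on this line, we can write $\log\cG=y_1y_2$ with $y_1=-\xi$ and $y_2$ smooth near $\zeta_*$. Then
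\[
y_2|_{\xi=0}=2\kappa\Big(1-\frac1{\eta^2+1/4}\Big),
\]
so $(y_1,y_2)$ are coordinates centered at $\zeta_*$. By \eqref{eq:three} and \eqref{eq:xi},
\[
\partial_\tau y_1=g\,y_1,\quad g(0,0)=\sqrt3,\qquad\dd\arg D=f\,\frac{\dd y_1}{y_1},\quad f(0,0)=\frac\kappa{\sqrt3},
\]
where $f$ and $g$ are smooth.

Fix a small $r>0$ and set $\varepsilon=\log(1-2\kappa b)$. For small $b<0$, the orbit enters the square $[0,r]^2$ at $(\varepsilon/r,r)$ and leaves it at $(r,\varepsilon/r)$. The orbit through $(r,0)$ lies in the quadrant considered above, so it meets the real axis transversally. Hence the parts of the half-orbit outside the square contribute to $\Theta/2$ a function that is $C^1$ up to $\varepsilon=0$. The part inside contributes $\int_{\varepsilon/r}^rf(y_1,\varepsilon/y_1)\,\dd y_1/y_1$, whose derivative in $\varepsilon$ is
\[
\frac1\varepsilon\Big(-f(\varepsilon/r,r)+\int_{\varepsilon/r}^r(\partial_2f)(\varepsilon/y_2,y_2)\,\dd y_2\Big)=-\frac{f(0,0)+o(1)}\varepsilon.
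\]
Therefore $\Theta'(b)\sim2\kappa/(\sqrt3\,|b|)$ as $b\uparrow0$.
\end{proof}

\section{The billiard framework}\label{sec:bill}

We now allow any number of scatterers. Let $I_j$ be the interval of Lemma~\ref{lem:scat} for $\kappa=\kappa_j$.

\subsection{Beams}
The families of orbits that we steer are the following.

\begin{definition}
A \emph{beam of size $h$ aimed at $z_j$} is a $C^1$ curve $b\mapsto(t,Z,D,c)(b)$ of times and configurations, defined for $b\in I_j$, such that
\begin{equation}\label{eq:beam}
\zeta_j=b+iR,\qquad|\partial_b(t,Z,\log D)|\le h^{1/2}.
\end{equation}
Here $R\in[\frac12h^{-3/4},2h^{-3/4}]$ is independent of $b$. The point given by the midpoint of $I_j$ is the \emph{center} of the beam, and we require $d=h$ there.

Given $\beta>0$, the flight from $z_j$ to $z_k$ is \emph{clear} for this beam if the following holds at the center. All distances between scatterers lie in $[h^\beta,h^{-\beta}]$, and the scatterers other than $z_j,z_k$ are at distance at least $h^\beta$ from the segment $[z_j,z_k]$.
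\end{definition}

On a beam aimed at $z_j$, we assign the impulse of the dipole to its target by setting
\begin{equation}\label{def:Y}
Y=Z+\kappa_j^{-1}D\,\mathbf e_j.
\end{equation}

\begin{proposition}\label{prop:bounce}
There are a numerical constant $\beta\in(0,1/100]$, and constants $h_0,C$ depending only on the circulations, with the following property. Let $\cB$ be a beam of size $h\le h_0$ aimed at $z_j$, for which the flight to $z_k$ is clear. Then the orbits issued from a subinterval of $I_j$ cross a beam $\cB'$ aimed at $z_k$, of size $h'\in[h/2,2h]$. The induced map $b\mapsto b'$ is a diffeomorphism onto $I_k$, with $|\partial_bb'|\ge2$.

For any of these orbits, let $t<t'$ be the two crossing times. Extend $Y$ to $[t,t']$ by affine interpolation of its values on $\cB$ and $\cB'$. Then:
\begin{enumerate}[label=\roman*)]
\item $\frac12h\ell\le t'-t\le2h\ell$, where $\ell=|z_j-z_k|$ at the center of $\cB$;
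\item on $[t,t']$ we have $|Z-Y|\le h^{1/2}$ and
\begin{equation}\label{eq:effective}
|\dot Y-V(Y)-W^{jk}(Y)|\le h^{1/5};
\end{equation}
\item on $[t,t']$ we have $d\le Ch$, any two vortices are at distance at least $h/C$, and $c$ is within $Ch^{1/4}$ of the segment $[z_j,z_k]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We write $O_*(g)$ for a quantity bounded by $Ch^{-q\beta}g$, where $q$ is a numerical constant independent of $\beta$ and of the circulations. Finitely many exponents $q$ occur, and we choose $\beta$ so that $q\beta\le1/100$ for all of them. The subscript $\circ$ denotes values at the center of $\cB$.

\step{The encounter.} Let $U$ be the velocity generated by the scatterers other than $z_j$. In the time $\tau$, the unknowns $\zeta=\zeta_j$ and $\log D$ satisfy \eqref{eq:three} with $\kappa=\kappa_j$, up to the respective additional terms
\[
E_1=\bar D\Big(\frac{U(p_+)+U(p_-)}2-U(z_j)\Big)-\zeta E_2,\qquad E_2=\bar D\big(U(p_+)-U(p_-)\big).
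\]
As remaining unknowns we take $t$ and $Z+\kappa_j^{-1}D\,\mathbf e_j=:\tilde Y$. By \eqref{eq:dip}, the singular term $q_j$ cancels in the equation for $\tilde Y$.

Consider a small fixed neighborhood of the orbit in Lemma~\ref{lem:scat}, with $|Z-Z_\circ|\le h^{1/3}$. There $d$ is comparable to $h$, we have $|p_\pm-z_j|\le Ch^{1/4}$, and the other scatterers are at distance at least $h^\beta/2$. Therefore
\[
E_1,\,E_2=O_*(h^2R),\qquad\partial_\tau(t,\tilde Y)=O_*(h^2),
\]
and the same bounds hold for the first derivatives with respect to $(\zeta,\log D,\tilde Y)$.

The first and second derivatives of the right-hand side of \eqref{eq:three} are $O((1+|\eta|)^{-2})$, which has bounded integral by \eqref{eq:scatbounds}. The encounter lasts a time $O(R)$, and $h^2R^2\le4h^{1/2}$. We apply Gr\"onwall's inequality to the equations and to their linearization. It shows that the orbit and its $b$-derivative differ from the unperturbed ones by $O_*(h^{1/2})$. The section $\eta=-R$ is crossed with $\partial_\tau\eta\le-1/4$. On this section we thus have, in $C^1(I_j)$,
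\begin{equation}\label{eq:exit}
(\xi,\log D,t,Z)=\big(b,\ \log D_\circ+i\Theta_R(b),\ t_\circ,\ Z_\circ\big)+O_*(h^{1/2}).
\end{equation}
Along each orbit, $(t,\tilde Y)$ has changed by $O_*(h^2R)=O_*(h^{5/4})$.

\step{The flight.} Let $v_*=(z_k-z_j)_\circ/\ell$, and write the exit direction as $v=v_*e^{i\phi}$. By \eqref{eq:exit} and Lemma~\ref{lem:scat}, there is an interval $J\subset I_j$ on which a determination of $\phi$ runs through $[-h^{1/5},h^{1/5}]$, with $|\partial_b\phi|\ge1/C$.

For $b\in J$ we follow the orbit until $\Im\zeta_k=h^{-3/4}$, in the time $s$ defined by $\dd t=h\,\dd s$. Let $r=\min(h^\beta,\min_l|c-z_l|)$. Then \eqref{eq:dip} reads
\begin{equation}\label{eq:flight}
\partial_sc=\frac hd\,v+O(h/r^2),\qquad\partial_s(t,Z,\log D)=O(h/r^2).
\end{equation}
The first derivatives of the error terms with respect to $(c,Z,\log D)$ are $O(h/r^3)$.

Dropping the errors gives a free flight along a straight line, of length at most $2h^{-\beta}$. Measured along this line, it starts at distance at least $h^{1/4}/C$ past $z_j$ and stops at distance at least $h^{1/4}/C$ before $z_k$. It stays at distance $h^\beta/2$ or more from the other scatterers. Hence
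\begin{equation}\label{eq:integrals}
\int r^{-2}\,\dd s=O_*(h^{-1/4}),\qquad\int r^{-3}\,\dd s=O_*(h^{-1/2}).
\end{equation}
The linearized free flow is $O_*(1)$. By Duhamel's formula and a continuity argument, the true flight differs from the free one by $O_*(h^{3/4})$. This is much smaller than $r$, so \eqref{eq:integrals} remains valid along it. In the same way, the $b$-derivatives of the two flights differ by $O_*(h^{1/2})$.

The final section is the zero set of $\Re((c-z_k)\bar v)+h^{-3/4}d$, and the $s$-derivative of this function is $1+o(1)$. So the crossing time, and the whole state on the final section, have $b$-derivative $O_*(1)$.

\step{The new beam.} The quantity $B=\Im((c-z_k)\bar v)$ is constant along a free flight. At the start of the flight $c=z_j+D(\xi-iR)$, so that $B=\Im((z_j-z_k)\bar v)+\xi d$. Also $\partial_sB=O_*(h/r^2)=O_*(h^{1/2})$, which controls the effect of varying the crossing time. On the final section we obtain
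\begin{equation}\label{eq:B}
B=\ell\sin\phi+O_*(h^{1/2})\qquad\text{in }C^1(J).
\end{equation}
The new impact parameter is $b'=B/d$. At the two endpoints of $J$ it has opposite signs and modulus larger than $h^{-1/2}$. Wherever $b'\in I_k$, the derivative $\partial_bb'=d^{-1}\partial_bB+O_*(1)$ has a fixed sign and modulus at least $h^{\beta-1}/C$.

Hence a subinterval of $J$ is mapped diffeomorphically onto $I_k$, and on it
\[
\partial_{b'}(t,Z,\log D)=O_*(h).
\]
Since $d=h(1+O_*(h^{1/2}))$ on the final section, this is a beam.

\step{The effective equation.} On the selected orbits $B=O(h)$, so $\phi=O_*(h^{1/2})$ by \eqref{eq:B}. Together with the bounds above, this gives iii). It also gives
\[
t'-t=h\ell+O_*(h^{5/4}),\qquad D(t')=ihv_*+O_*(h^{3/2}),
\]
and i) follows.

During the flight, \eqref{eq:integrals} yields $\int|q_l|\,\dd t=O_*(h^{7/4})$. So $D$ is constant up to $O_*(h^{7/4})$, and $\dot Z=V(Z)$ up to a term whose integral has the same size. We add the change of $\tilde Y$ during the encounter, and recall that \eqref{def:Y} refers to $z_j$ at time $t$ and to $z_k$ at time $t'$. This gives
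\[
Y(t')-Y(t)=(t'-t)V(Y(t))+D(t')\Big(\frac{\mathbf e_k}{\kappa_k}-\frac{\mathbf e_j}{\kappa_j}\Big)+O_*(h^{5/4}).
\]
Finally $v_*/\ell=1/(\bar z_k-\bar z_j)_\circ$, and both $Z$ and $Y$ are within $O_*(h)$ of $Y(t)$ on $[t,t']$. Dividing by $t'-t$ and using \eqref{def:W}, we obtain ii).
\end{proof}

\subsection{Walks}
A \emph{walk} is a sequence of beams, each obtained from the previous one by Proposition~\ref{prop:bounce}. The \emph{orbits} of a finite walk are those that cross all its beams. Their initial parameters form a nonempty compact interval, whose length is at most $C2^{-m}$ after $m$ steps. An infinite walk therefore has exactly one orbit. Along an orbit, $Y$ is continuous and piecewise affine, and it satisfies \eqref{eq:effective} with the pair $jk$ of the current flight.

We build walks inductively, choosing each target from the center of the current beam. By \eqref{eq:beam}, every orbit crosses this beam at a point where $(t,Z)$ is within $Ch^{1/2}$ of the central value. The center itself lies on an orbit of the walk built so far. Estimates for the orbits of that walk can therefore be used to check that the next flight is clear.

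On each beam of a walk the dipole is at distance at least $h^{1/4}/C$ from all scatterers. By \eqref{eq:energy},
\begin{equation}\label{eq:size}
d=e^H\prod_{l<l'}|z_l-z_{l'}|^{\kappa_l\kappa_{l'}}\,\big(1+O(h^{3/4})\big).
\end{equation}

\section{The effective dynamics}\label{sec:eff}

From now on the circulations are those in \eqref{eq:circ}. We fix $A>0$ with $A^2\beta\ge3$. Along an orbit of a walk we write
\[
Y=(x_0+w,\ x_0-w,\ x_1,\dots,x_n),\qquad\rho=|w|.
\]
The values of $t$, $x$ and $\rho$ for a beam are those at its center.

All our beams satisfy $|H|\le1$, a condition that is preserved along walks. Suppose that $x$ lies in a compact set of configurations of distinct points and that $\rho$ is small. Then \eqref{eq:size} gives
\begin{equation}\label{eq:hrho}
C^{-1}\rho^{A^2}\le h\le C\rho^{A^2},\qquad\text{so that}\qquad h^\beta\le\rho^2,\quad h^{1/5}\le\rho^{10}.
\end{equation}
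In particular, a flight is clear as soon as the other scatterers are at distance $\rho/100$ or more from its segment. The differences between $Y$, $Z$ and their central values are $O(\rho^{10})$, and will be negligible.

Beams with $|H|\le1$ exist for any $t$, any such $x$ and any small $w$, up to an error $O(h)$ in $Y$. It suffices to take $t,Z,D$ independent of $b$, with $d$ equal to the product in \eqref{eq:size}.

The self-interaction of the binary contributes $iA/(2\bar w)$ to $\dot w$, which does not change $\rho$. During a flight between $z_j$ and $z_k$ with $j,k\ge1$, \eqref{eq:effective} therefore gives
\begin{equation}\label{eq:cruise}
\dot x=V(x)+W^{jk}(x)+O(\rho),\qquad\dot\rho=O(\rho).
\end{equation}
Here $V$ and $W^{jk}$ refer to the circulations $(\kappa_0,\dots,\kappa_n)$, with $\kappa_0=2A$.

During a flight between $z_1$ and $z_\sigma$, where $\sigma\in\{+,-\}$, it gives instead $\dot x=O(1)$ and
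\[
\dot w=\frac{iA}{2\bar w}+\frac{i\sigma}{2A(\bar x_0-\bar x_1)}+O(\rho).
\]
Setting $\ell=|x_0-x_1|$ and $\phi=\arg\big(w/(x_0-x_1)\big)$, we obtain
\begin{equation}\label{eq:pump}
\dot\rho=\frac{\sigma\sin\phi}{2A\ell}+O(\rho),\qquad\dot\phi=\frac A{2\rho^2}+O(\rho^{-1}).
\end{equation}

\subsection{Changing the size of the binary}
The size of the binary, and with it the size of the dipole, can be changed by any factor in a short time.

\begin{lemma}\label{lem:pump}
Let $\cK$ be a compact set of configurations of distinct points, in which no $x_l$ with $l\ge2$ lies on $[x_0,x_1]$. There are $C,\rho^*>0$ with the following property.

Let $\rho_0,\rho_1\in(0,\rho^*]$, and consider a beam aimed at $z_1$ with $x\in\cK$ and $\rho=\rho_0$. It is the start of a finite walk ending in a beam aimed at $z_1$ with $\rho\in[\rho_1/2,2\rho_1]$. In this walk the dipole alternates between $z_1$ and the binary. Along its orbits $|\dot x|\le C$ and
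\[
\tfrac12\min(\rho_0,\rho_1)\le\rho\le2\max(\rho_0,\rho_1).
\]
The duration of the walk and the displacement of $x$ add up to at most $C\max(\rho_0,\rho_1)$.
\end{lemma}

\begin{proof}
Let $\varsigma$ be the sign of $\rho_1-\rho_0$. We work in a small compact neighborhood of $\cK$, which $x$ does not leave within the stated time if $\rho^*$ is small. At each beam aimed at $z_1$ we stop if $\rho\in[\frac34\rho_1,\frac32\rho_1]$. Otherwise we make a round trip to $z_\sigma$, where $\sigma$ is chosen as follows.
\begin{itemize}
\item If $|\sin\phi|\ge1/10$, we take $\sigma=\varsigma\operatorname{sign}(\sin\phi)$.
\item If $|\sin\phi|<1/10$, we take the member of the binary that is closer to $z_1$.
\end{itemize}
By \eqref{eq:hrho}, $\phi$ differs by $O(\rho)$ from the value used in this choice during the whole round trip. In both cases the other member of the binary is at distance at least $\rho/10$ from the segment, so both flights are clear. Moreover,
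\[
\varsigma\sigma\sin\phi\ge|\sin\phi|-\tfrac14.
\]

By \eqref{eq:pump}, $\phi$ is increasing, and it increases by $\pi$ in a time comparable to $\rho^2$. During such a half turn, $\rho$ and $\ell$ vary by $O(\rho^2)$, and
\[
\varsigma\frac{\dd\rho}{\dd\phi}\ge\frac{\rho^2}{A^2\ell}\Big(|\sin\phi|-\frac14-C\rho\Big).
\]
The integral of $|\sin\phi|-1/4$ over a half turn is $2-\pi/4>0$. So over each half turn $\varsigma\rho$ increases by at least a fixed multiple of the elapsed time, and within a half turn it never falls back by more than $C\rho^2$.

This gives the bounds on $\rho$ and on the duration. Since $\rho$ is bounded below, so is the duration of each flight. The stopping condition is therefore met after finitely many steps.
\end{proof}

\subsection{Following a controlled trajectory}
Let $n\ge2$. A solution of \eqref{eq:control} is \emph{admissible} if at all times its points are distinct, and none of them lies in the interior of $[x_0,x_1]$ or of a segment $[x_j,x_k]$ with $1\le j<k\le n$. A beam is \emph{$\lambda$-close to $x^*$ at time $t_0$} if $|t-t_0|+|x-x^*(t_0)|\le\lambda$.

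\begin{lemma}\label{lem:cruise}
Let $x^*$ be an admissible solution of \eqref{eq:control} on $[t_0,t_1]$, extended by constants outside this interval. There is $M\ge1$ such that, for every $\epsilon>0$, there is $\lambda>0$ with the following property.

Consider a beam aimed at $z_1$ that is $\lambda$-close to $x^*$ at time $t_0$ and has $\rho=\rho_0\le\lambda$. It is the start of a finite walk ending in a beam aimed at $z_1$ that is $\epsilon$-close to $x^*$ at time $t_1$. The orbits of this walk exist beyond time $t_1$, and along them
\[
|x(t)-x^*(t)|\le\epsilon,\qquad M^{-1}\rho_0\le\rho\le M\rho_0.
\]
\end{lemma}

\begin{proof}
Divide $[t_0,t_1]$ into $L$ equal intervals. Split each of them into consecutive pieces, one for each pair $jk$, with length equal to the integral of $\theta_{jk}$ over that interval. We say that $jk$ is \emph{scheduled} on its pieces. Outside $[t_0,t_1]$ we schedule the pair $12$.

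At each beam we look at the pair scheduled at the current time. If the current target belongs to this pair, we send the dipole to the other member. Otherwise we send it to either member. Once $t\ge t_1+\rho_0$, we return to $z_1$ and stop.

As long as $x$ stays in a small neighborhood of the range of $x^*$, all flights are clear and \eqref{eq:cruise} holds. This gives the bounds on $\rho$, with $M$ independent of $L$ and $\epsilon$, and it shows that the walk is finite.

Let $\chi_{jk}(t)$ be the indicator function of the flights between $z_j$ and $z_k$ along a given orbit. It agrees with the schedule except near the switching times, on a set of measure at most $CL\rho_0$. Hence the primitive of $\chi_{jk}-\theta_{jk}$ on $[t_0,t_1]$ is bounded by $C(L^{-1}+L\lambda)$. By \eqref{eq:cruise},
\[
\frac{\dd}{\dd t}(x-x^*)=O(|x-x^*|)+\sum_{j<k}(\chi_{jk}-\theta_{jk})W^{jk}(x^*)+O(\lambda)\qquad\text{on }[t_0,t_1].
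\]
The functions $W^{jk}(x^*)$ are Lipschitz in time, so the sum can be integrated by parts. The times spent outside $[t_0,t_1]$ contribute $O(\lambda)$. Gr\"onwall's inequality now gives $|x-x^*|\le C(L^{-1}+L\lambda)$. We first choose $L$ large and then $\lambda$ small, which also keeps $x$ in the required neighborhood.
\end{proof}

\section{Construction of the singularities}\label{sec:constr}

\subsection{Bounded singularities}\label{sec:bounded}
\begin{proof}[Proof of Theorem~\ref{thm:painleve}\,ii)]
Fix distinct points $x_0,\dots,x_n$, no three of which are collinear. Let $\cK$ be a small closed ball of such configurations around them. Take a beam $\cB_0$ aimed at $z_1$, with $t\equiv0$, with $x$ at the center of $\cK$, and with $\rho=\rho_0$ small.

We apply Lemma~\ref{lem:pump} repeatedly, with the successive targets $\rho_m=8^{-m}\rho_0$. Let $\cB_m$ be the beam reached after $m$ applications. The total duration and the total displacement of $x$ are at most $C\sum_m\rho_m\le C\rho_0$. So $x$ remains in $\cK$ if $\rho_0$ is small, and the construction never stops.

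The resulting infinite walk has an orbit $z$, defined on $[0,T)$ with $T\le C\rho_0$. As $t\to T$, the Lipschitz function $x$ converges to some $x^T\in\cK$, while $\rho\to0$ and $d\to0$. By Proposition~\ref{prop:bounce}\,iii), the solution is bounded. Each application of the lemma contains at least one round trip, since $\rho$ has to decrease. So $p_\pm$ accumulate both at $x_0^T$ and at $x_1^T\ne x_0^T$.
\end{proof}

\subsection{Shadowing up to the singular time}
The next result turns any admissible controlled trajectory, however singular at $t=0$, into a solution of \eqref{eq:HK}.

\begin{theorem}\label{thm:shadow}
Let $x^*$ be an admissible solution of \eqref{eq:control} on $(0,T]$, and let $\epsilon:(0,T]\to(0,\infty)$ be continuous. There is a solution of \eqref{eq:HK} on $(0,T]$, with the circulations \eqref{eq:circ}, such that
\begin{equation}\label{eq:shadow}
|z_+-x_0^*|+|z_--x_0^*|+\sum_{j=1}^n|z_j-x_j^*|+|p_+-p_-|\le\epsilon(t).
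\end{equation}
\end{theorem}

\begin{proof}
Set $t_m=2^{-m}T$. The $m$-th \emph{leg} will consist of an application of Lemma~\ref{lem:pump} near time $t_{m+1}$, followed by an application of Lemma~\ref{lem:cruise} on $[t_{m+1},t_m]$. Let $M_m$ be the constant of Lemma~\ref{lem:cruise} for this interval. Let $C_m,\rho_m^*$ be the constants of Lemma~\ref{lem:pump} for a small closed ball $\cK_m$ around $x^*(t_{m+1})$.

We choose $\epsilon_m,\lambda_m,\rho_m$ in this order, for $m=0,1,2,\dots$. Conditions that involve the index $-1$ are void.
\begin{itemize}
\item We take $\epsilon_m\le\lambda_{m-1}/2$, smaller than $t_{m+2}$ and than the radius of $\cK_m$. We also take it so small that errors of size $2\epsilon_m$ in $t$, $x$ and $\rho$ imply \eqref{eq:shadow} near $[t_{m+1},t_m]$.
\item We take $\lambda_m\le\epsilon_m$ as given by Lemma~\ref{lem:cruise} for $\epsilon=\epsilon_m$.
\item We take $\rho_m\le\rho_m^*$ with $(C_m+2)\rho_m\le\lambda_m/2$ and $2M_m\rho_m\le\min(\epsilon_m,\rho_{m-1})$.
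\end{itemize}

Suppose that a beam aimed at $z_1$ is $\lambda_m/2$-close to $x^*$ at time $t_{m+1}$ and has $\rho\le\rho_m$. Lemma~\ref{lem:pump} brings $\rho$ into $[\rho_m/2,2\rho_m]$, and the new beam is still $\lambda_m$-close. Lemma~\ref{lem:cruise} then leads to a beam that is $\epsilon_m$-close to $x^*$ at time $t_m$, with
\[
\frac{\rho_m}{2M_m}\le\rho\le2M_m\rho_m\le\rho_{m-1}.
\]
This beam satisfies the initial assumption with $m-1$ in place of $m$.

For each $m$ we can therefore start at time $t_{m+1}$, from $x^*(t_{m+1})$, and run through the legs $m,m-1,\dots,0$. We obtain a solution $z^m$ of \eqref{eq:HK} on $[t_{m+1},T]$ that satisfies \eqref{eq:shadow}.

On a fixed leg $l<m$, the size $\rho$ is bounded below independently of $m$. By \eqref{eq:hrho} and Proposition~\ref{prop:bounce}\,iii), so are all mutual distances, and the positions are bounded. On each interval $[t,T]$ with $t>0$, the solutions $z^m$ with $m$ large thus stay in a fixed compact set without collisions. A subsequence converges, locally uniformly on $(0,T]$, to the required solution.
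\end{proof}

\subsection{Escape to infinity}
It remains to find a controlled trajectory that comes from infinity. Let $n=4$ and
\[
\varpi_j=i^{\,j+1},\qquad\kappa_j=\varpi_j^2/\sqrt2,\qquad j=1,\dots,4.
\]
These are the circulations of Theorem~\ref{thm:escape}, and $\sum_{1\le j<k\le4}\kappa_j\kappa_k=-1$. We first show that, near the square $\varpi$, every small velocity satisfying two linear constraints is produced by a control.

\begin{lemma}\label{lem:square}
There is $\lambda>0$ with the following property. Let $s,f\in\C^4$ satisfy $|s-\varpi|+|f|\le\lambda$ and
\begin{equation}\label{eq:constraints}
\sum_j\kappa_jf_j=0,\qquad\sum_j\kappa_j\bar s_jf_j=0.
\end{equation}
Then there are symmetric weights $\theta_{jk}>0$, continuous in $(s,f)$, such that
\[
\sum_{j<k}\theta_{jk}=1,\qquad\kappa_jf_j=i\sum_{k\ne j}\frac{\kappa_j\kappa_k+\theta_{jk}}{\bar s_j-\bar s_k}.
\]
\end{lemma}

\begin{proof}
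For a real symmetric array $a=(a_{jk})_{j\ne k}$, define $g=\mathsf M_sa$ by $g_j=\sum_{k\ne j}a_{jk}/(\bar s_j-\bar s_k)$. Then
\[
\sum_jg_j=0,\qquad\sum_j\bar s_jg_j=\sum_{j<k}a_{jk}\in\R.
\]
A vector $y\in\C^4$ is orthogonal to the range of $\mathsf M_s$ if and only if $\Re\big((y_j-y_k)(\bar s_j-\bar s_k)\big)=0$ for all $j,k$. Since the $s_j$ are not collinear, this means that $y$ is an infinitesimal rigid motion. So the range has real dimension five, and it equals
\[
\Big\{g:\ \sum_jg_j=0,\ \Im\sum_j\bar s_jg_j=0\Big\}.
\]
Consequently, $\mathsf M_s$ maps the hyperplane $\{\sum_{j<k}a_{jk}=0\}$ onto $\{\sum g_j=\sum\bar s_jg_j=0\}$. This restriction has constant rank for $s$ near $\varpi$, so its Moore--Penrose inverse $\mathsf M_s^+$ is continuous in $s$.

The array $a^0_{jk}=\kappa_j\kappa_k+1/6$ equals $-1/3$ on the sides of the square and $2/3$ on its diagonals. It lies in the hyperplane, and a direct computation gives $\mathsf M_\varpi a^0=0$. With $g_j=-i\kappa_jf_j$, we set
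\[
a=a^0+\mathsf M_s^+(g-\mathsf M_sa^0),\qquad\theta_{jk}=a_{jk}-\kappa_j\kappa_k.
\]
Then $\mathsf M_sa=g$, the weights add up to one, and $\theta_{jk}=1/6+O(\lambda)$.
\end{proof}

\begin{proposition}\label{prop:swim}
Let $X\in C^1((0,1])$ be real and nonincreasing, with $X(t)\to+\infty$ as $t\to0$. For some $T>0$, system \eqref{eq:control} has an admissible solution on $(0,T]$ such that $x_0\to0$ and $x_j-X\to0$ for $j=1,\dots,4$, as $t\to0$.
\end{proposition}

\begin{proof}
Define
\[
\alpha(t)=\int_0^t\Big(1+\max_{[t',1]}|\dot X|\Big)^{-1}\dd t'.
\]
Then $0<\dot\alpha\le1$, $\alpha\le t$ and $\alpha|\dot X|\le t$. We look for a solution of the form
\[
x_j=X+\alpha\varpi_j+P\varpi_j^2+S\varpi_j^3,\qquad j=1,\dots,4,
\]
with complex unknowns $P$, $S$ and $x_0$.

Let $U(y)=2iA/(\bar y-\bar x_0)$ be the velocity generated by $x_0$, and expand $U(x_j)=\sum_{m=0}^3U_m\varpi_j^m$. We will apply Lemma~\ref{lem:square} with
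\[
s_j=\frac{x_j-X}\alpha,\qquad f_j=\alpha\big(\dot x_j-U(x_j)\big).
\]
The constraints \eqref{eq:constraints} are equivalent to
\begin{equation}\label{eq:PS}
\dot P=U_2,\qquad\alpha(\dot S-U_3)+\bar P(\dot X-U_0)+\bar S(\dot\alpha-U_1)=0.
\end{equation}
We solve \eqref{eq:PS} together with $\dot x_0=i\sum_{j=1}^4\kappa_j/(\bar x_0-\bar x_j)$, starting from $P=S=x_0=0$ at a small time $t_1>0$.

Suppose that $X\ge10$ on $(0,T]$. As long as $|P|,|S|\le\alpha$ and $|x_0|\le1$, a Taylor expansion of $U$ at $X$ gives
\[
|U_0|+|\dot x_0|\le C,\qquad|U_1|+|U_3|\le C\alpha,\qquad|U_2|\le C|P|+C\alpha^2X^{-3}.
\]
Since $\alpha^2X^{-3}$ is nondecreasing, Gr\"onwall's inequality yields $|P|\le Ct\,\alpha^2X^{-3}$. The second equation in \eqref{eq:PS} then gives
\[
\frac{\dd}{\dd t}\frac{|S|}\alpha\le\frac{|\dot S|}\alpha-\frac{|S|\dot\alpha}{\alpha^2}\le C+Ct\,|\dot X|X^{-3}.
\]
Because $\int_0^T|\dot X|X^{-3}\,\dd t\le1$, we conclude that
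\begin{equation}\label{eq:PSbounds}
|P|+|S|\le Ct\alpha,\qquad|x_0|\le Ct.
\end{equation}
The constants are independent of $t_1$, so the solution exists up to a time $T>0$ that is independent of $t_1$. Letting $t_1\to0$ along a subsequence, we obtain a solution on $(0,T]$ that satisfies \eqref{eq:PSbounds}.

By \eqref{eq:PS} and \eqref{eq:PSbounds}, we have $|s-\varpi|+|f|\le Ct$. After decreasing $T$, Lemma~\ref{lem:square} provides a continuous control for which $x$ solves \eqref{eq:control}.

The points $x_1,\dots,x_4$ are close to the vertices of a square, and $x_0$ is far from them. Since $\varpi_1=-1$, the segment $[x_0,x_1]$ lies in the half-plane $\{\Re y\le\Re x_1\}$, which contains none of $x_2,x_3,x_4$. So the solution is admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:escape}]
Apply Proposition~\ref{prop:swim} to the function $X(1-t)$, and then Theorem~\ref{thm:shadow} with $\epsilon(t)=t$. If $z$ is the resulting solution, then $\bar z(1-t)$ has the required properties.
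\end{proof}

\section{Four vortices or fewer}\label{sec:four}

In this section we prove Theorem~\ref{thm:painleve}\,i). Let $z_1,\dots,z_N$ solve \eqref{eq:HK} on $[0,T)$, with $N\le4$ and $T<\infty$. We assume that $z_1$ has no limit as $t\to T$, and derive a contradiction.

\step{Clusters.} Let $\mu(t)=\sum_j\kappa_j\delta_{z_j(t)}$. For $\varphi\in C_c^2(\R^2)$, symmetrizing \eqref{eq:HK} as in \eqref{eq:weak} gives $|\frac{\dd}{\dd t}\langle\mu,\varphi\rangle|\le C\|\nabla^2\varphi\|_\infty$. Hence $\mu(t)$ converges to a measure $\mu_T$ with finite, possibly empty, support $\cA$, and
\begin{equation}\label{eq:lip}
|\langle\mu(t)-\mu_T,\varphi\rangle|\le C(T-t)\|\nabla^2\varphi\|_\infty.
\end{equation}

Given $t_m\to T$, pass to a subsequence along which all the distances $|z_j-z_k|$ and $|z_j-a|$, with $a\in\cA$, converge in $[0,\infty]$. A \emph{cluster} is a maximal set of vortices whose mutual distances tend to zero. It is \emph{neutral} if its circulations add up to zero.

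We test \eqref{eq:lip} with a small fixed bump, centered either at $z_j(t_m)$ or at a point of $\cA$. This shows that each non-neutral cluster converges to a point of $\cA$, and that each point of $\cA$ is the limit of such a cluster. We also note that the interaction energy between a neutral cluster and a vortex outside it tends to zero.

\step{The cluster of $z_1$.} Since $z_1$ is continuous and has no limit, there are $r_0>0$ and times $t_m\to T$ at which $\operatorname{dist}(z_1,\cA)\ge r_0$. Consider more generally any sequence of times tending to $T$ along which this distance is bounded below. The cluster $\Sigma$ of $z_1$ is then neutral, so it has at least two elements. Let $\Lambda\to0$ be its diameter. Its internal energy is
\begin{equation}\label{eq:HS}
H_\Sigma=\frac12\sum_{j\in\Sigma}\kappa_j^2\,\log\Lambda-\sum_{j<k\in\Sigma}\kappa_j\kappa_k\log\frac{|z_j-z_k|}\Lambda.
\end{equation}
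There are three cases.

\emph{Case 1: $\Sigma$ contains all the vortices.} By neutrality and $\Lambda\to0$, the conserved quantity $\sum\kappa_jz_j$ vanishes. Then $\sum\kappa_j|z_j|^2=\sum\kappa_j|z_j-z_1|^2$, so this quantity vanishes too. Along a subsequence, the points $(z_j-z_1)/\Lambda$ converge to at least two distinct points $y_l$. If $\gamma_l$ is the total circulation converging to $y_l$, then
\[
\sum\gamma_l=0,\qquad\sum\gamma_ly_l=0,\qquad\sum\gamma_l|y_l|^2=0.
\]
If there are four points $y_l$, the last sum in \eqref{eq:HS} is bounded. If there are at most three, each of them is missed by some circle through the others, and this forces all $\gamma_l$ to vanish. The vortices then form two opposite pairs, and the second term in \eqref{eq:HS}, with its sign, is bounded above. In either situation $H=H_\Sigma\to-\infty$, which is impossible.

\emph{Case 2: $\Sigma$ is a pair and is not the whole system.} Then $H_\Sigma\to-\infty$, so there must be two other vortices whose mutual energy tends to $+\infty$. If they belonged to different clusters, they would converge to distinct points of $\cA$, and their energy would be bounded. So they form a cluster and have the same sign. In particular $\cA$ is a single point $a$, to which they converge.

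\emph{Case 3: $\Sigma$ is a triple and $N=4$.} The fourth vortex converges to the only point $a$ of $\cA$, and $H_\Sigma$ is bounded. In \eqref{eq:HS}, only the pair with equal signs can compensate the first term. So its two vortices are at distance $o(\Lambda)$.

\smallskip
We have proved that $\cA=\{a\}$. Since the sequence was arbitrary, we also have the following uniform statement for $r=r_0/5$. As $t\to T$ with $|z_1(t)-a|\ge r$, the vortex $z_1$ belongs to a neutral set $\Sigma$ of diameter $\Lambda=o(1)$. The positive and negative parts of $\Sigma$ have diameter $o(\Lambda)$, and the remaining vortices are at distance $o(1)$ from $a$. By continuity, $\Sigma$ is constant on each time interval where $|z_1-a|\ge r$.

\step{An outgoing dipole does not return.} On such an interval, let $c_\pm$ be the centers of vorticity of the two parts of $\Sigma$. Let $\pm\gamma$ be their circulations and set $D=c_+-c_-$, so that $\gamma D=\sum_\Sigma\kappa_jz_j$ and $|D|\sim\Lambda$. The internal interactions do not change $D$. The velocity generated by the remaining vortices has Lipschitz constant at most $C/r^2$ near $\Sigma$. Hence
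\[
|\dot D|\le Cr^{-2}|D|,\qquad\dot c_+=-\frac{i\gamma}{\bar D}\,(1+o(1)).
\]
The first bound shows that the interval cannot extend up to $T$, because $D$ would have to tend to zero.

For large $m$, the time $t_m$ therefore lies in an interval $[t',t'']$, with $t'\to T$, on which $|z_1-a|\ge r$ with equality at both ends. On this interval $\arg D$ varies by $o(1)$, and so does the direction of $\dot c_+$. The length of the path of $c_+$ is thus at most
\[
(1+o(1))\,|c_+(t'')-c_+(t')|\le(2+o(1))\,r.
\]
It follows that $|z_1(t_m)-a|\le4r<r_0$, a contradiction. \qed

\section{The vanishing viscosity limit}\label{sec:visc}

\begin{proof}[Proof of Theorem~\ref{thm:viscous}]
Let $z$, $x^T$ and the beams $\cB_m$ be those of Section~\ref{sec:bounded}. No three points of $x^T$ are collinear. The right-hand side of \eqref{eq:control} is bounded near $x^T$, uniformly in $\theta$. So there is $T'>T$ such that $x^\theta$ exists and is admissible on $[T,T']$ for every control.

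Fix $\theta$. The beam $\cB_m$ is $o(1)$-close to $x^\theta$ at time $T$, and its value of $\rho$ tends to zero. For large $m$, we apply Lemma~\ref{lem:cruise} to $\cB_m$, with a tolerance $\epsilon_m\to0$. Let $z^m$ be an orbit of the walk that goes from $\cB_0$ to $\cB_m$ and then continues as in that lemma. It is a solution of \eqref{eq:HK} defined from time $0$ to beyond $T'$.

The orbits $z^m$ and $z$ share a number of steps that tends to infinity, so $z^m(0)\to z(0)$. By continuous dependence, $z^m(t)\to z(t)$ for every $t<T$. For $T<t\le T'$, Lemma~\ref{lem:cruise} and \eqref{eq:hrho} give
\[
z^m_\pm(t)\to x_0^\theta(t),\qquad z^m_j(t)\to x^\theta_j(t),\qquad p^m_+(t)-p^m_-(t)\to0.
\]
Functions in $C_0(\R^2)$ are uniformly continuous, so the dipole does not contribute to the weak-$*$ limit.

We now take $z^{{\rm in},m}=z^m(0)$. For each fixed $m$, estimate \eqref{eq:Gallay} applies to $z^m$. We choose $\nu_m\le1/m$ so small that its right-hand side is at most $1/m$ on $(0,T']$. The Gaussians in \eqref{eq:Gallay} have width tending to zero. This proves the convergence for $t<T$, as well as \eqref{eq:limit}.

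Suppose that the limit satisfied \eqref{eq:weak} on a subinterval of $(T,T')$. We take test functions that are affine near one of the points $x^\theta_j$ and vanish near the others. They show that $\dot x^\theta=V(x^\theta)$ almost everywhere in that subinterval. On the other hand, $\sum_l\kappa_l\bar x_lW^{jk}_l(x)=i$ for every pair $jk$, by \eqref{def:W}. So \eqref{eq:control} implies
\[
\sum_{l=0}^n\kappa_l\,\bar x^\theta_l\,\big(\dot x^\theta_l-V_l(x^\theta)\big)=i\sum_{j<k}\theta_{jk}=i\qquad\text{for almost every }t,
\]
which is a contradiction.

Finally, let $n=3$. The points $x_1,x_2,x_3$ are not collinear, so $W^{12}$, $W^{13}$ and $W^{23}$ are linearly independent over $\R$. The trajectory $x^\theta$ therefore determines $\theta$ almost everywhere.
\end{proof}

\end{document}
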